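# Subpolynomial Approximation for Packing: Independent Sets of Arbitrary Curves and Polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the maximum weight independent set problem for strings, that is, for arbitrary curves or polygons in the plane. Using geometric separators assembled from a small sample of the input, we obtain a randomized polynomial-time algorithm with approximation ratio $2^{O(\log^{4/5}n\,\log\log n)}$. To our knowledge, this is the first ratio of the form $n^{o(1)}$ for string graphs.

## 1 Introduction

Labeling a map, laying out wires, and admitting routes in a planar network all require choosing many shapes that do not overlap. A round shape interacts only with its surroundings, and good approximations are known for such shapes. Long, winding shapes are much harder, since one of them can obstruct others throughout the instance. In this paper we assume nothing about the shapes except that they are connected.

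### 1.1 Independent Set of Strings Problem

Intersection graphs of curves in the plane are called *string graphs*. We use the following standard encoding.

**Independent Set of Strings Problem:** We are given a planar graph $H$ on $N$ vertices and $n$ connected subgraphs of $H$, called *objects*, each with a positive weight. The goal is to find a set of pairwise vertex-disjoint objects of maximum total weight.

This covers polygons and polygonal curves with any number of vertices. We triangulate their arrangement and represent each one by the edges it contains.

The problem is NP-hard, and much of the work on it concerns special shapes. Chan and Har-Peled [5] gave an approximation scheme for unweighted pseudo-disks. Mitchell [15] gave a constant factor for axis-parallel rectangles, and Grandoni et al. [9] extended this to convex polygons with a bounded number of directions. For segments, Agarwal and Mustafa [2] obtained the ratio $n^{1/2+o(1)}$. Fox and Pach [8] improved this to $n^{\varepsilon}$, also for curves that pairwise cross a bounded number of times.

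For general strings, Adamaszek, Har-Peled and Wiese [1] found a quasi-polynomial time approximation scheme (QPTAS); see also [16]. Recently, Bonnet and Chang [4] gave one that needs only the intersection graph. In polynomial time, the best known result is the $\mathrm{OPT}^{\varepsilon}$-approximation of Cslovjecsek, Pilipczuk and Węgrzycki [7] for the unweighted problem. Its exponent grows as $\varepsilon$ decreases, so each fixed polynomial running time gives a fixed power of $n$ in the worst case. It has been open whether a single polynomial-time algorithm can beat every such power.

### 1.2 Our Results

We answer this question affirmatively, with the ratio $2^{O(\log^{4/5}n\,\log\log n)}$ for arbitrary weighted strings.

We start from the separator method of [1], as developed by Bandyapadhyay, Bhowmick and Varadarajan [3]. One samples the optimal solution, draws vertical segments between the sampled objects, and finds a short cycle in the resulting planar map. The key idea of [3] is to trade this separator for a proxy from a restricted family, at little cost to the solution. There, the proxy consists of diagonals of a polygon.

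We make a different trade. Naming an object of the optimal solution takes $\log n$ bits, so a polynomial-time algorithm can afford only constantly many. We replace them by proxies from a sample of $2^{O(\log^{2/5}n)}$ input objects. If suitable proxies are missing from the sample, then a sizable part of the optimal solution lies in a very small part of the input, which is also progress. Related ideas appear in the recursion of [8] and in the coarse cuts of Chuzhoy and Ene [6].

Arbitrary strings cause two difficulties. First, a string can cross a vertical segment many times, so there is no evident sense in which a proxy can be as long as the objects it represents. We show that constantly many proxies jointly represent a whole class of objects. Second, the small parts of the input are defined by long lists of vertical segments, which the algorithm cannot guess. We keep these lists in the analysis only, and use planarity to place the proxies in sets with short descriptions. These two arguments are our main technical contribution.

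## 2 Cutting the Plane

### 2.1 Walls

We replace each object by a spanning tree and attach to it a private pendant edge. The new endpoint is the *mark* of the object. From now on $N\ge n$ is the number of vertices of the enlarged graph. We draw $H$ with straight edges so that the vertices have distinct $x$-coordinates. The objects are then trees in the plane, and two of them intersect exactly when they share a vertex.

The $x$-coordinates of the vertices divide the plane into vertical slabs. In each slab, for each run of consecutive edges crossing it, we fix a vertical segment that crosses exactly those edges. These $O(N^3)$ segments are the *walls*. We give them distinct $x$-coordinates, so they are pairwise disjoint.

**Lemma 1.** *Let $J$ be a set of pairwise disjoint objects with nonnegative weights.*

*(a) For $0<\varepsilon<1/2$, there is an $\varepsilon$-net of size $O(\varepsilon^{-1}\log\varepsilon^{-1})$. This is a set $X\subseteq J$ such that every wall missing $X$ meets less than an $\varepsilon$ fraction of the weight.*

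*(b) Any $k\ge1$ walls divide $J$ into $O(k^4)$ classes, according to which of these walls an object meets.*

*Proof.* Suppose that for each pair among five objects of $J$, some wall meets that pair and misses the other three. Pieces of these ten walls would join the five objects in a plane drawing of $K_5$. The same contradiction arises with the roles of walls and objects exchanged. Hence both the primal and the dual set system have VC-dimension at most 4.

A set system of bounded VC-dimension has $\varepsilon$-nets of the stated size [11]. One of VC-dimension at most 4 has $O(k^4)$ traces on $k$ elements [17]. ∎

### 2.2 Fences and Regions

Fix one vertical *line* in each slab, including the two unbounded slabs. Add two horizontal segments, the *sentinels*, which pass above and below $H$ and join the first line to the last.

Let $Y$ be a set of pairwise disjoint objects and sentinels. A *chord* of $Y$ is a segment of a line whose ends lie on members of $Y$ and whose interior meets none. The interior of a chord crosses either no edge of $H$, or the same edges as some wall. Thus statements about walls apply to chords.

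A *fence* consists of such a set $Y$, whose members are its *posts*, together with some chords of $Y$. Its *size* is the number of posts plus the number of chords. A *region* is a union of components of the complement of a fence, and its size is the size of that fence. Since posts are trees, a fence of size $k$ leaves at most $k+1$ components. So there are $N^{O(k)}$ regions of size at most $k$. We write $|W|$ for the number of marks in a region $W$.

The next lemma adapts the cycle separator arguments of [12, 10] to a graph with loops and parallel edges.

**Lemma 2.** *Let $Y$ consist of $m$ pairwise disjoint objects and sentinels, including both sentinels. Suppose we are given at least 200 items, each a vertex of $H$ or a chord of $Y$. In polynomial time we can find a fence made of $O(\sqrt m)$ members of $Y$ and $O(\sqrt m)$ chords of $Y$, and a partition of its complement into two regions, each containing at most $19/20$ of the items.*

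*Proof.* Draw $Y$ and all its chords. The drawing is connected, because every object is crossed by a line. Each bounded face lies between two consecutive lines, and only one vertex of $H$ lies between them. So each face has at most three chords on its boundary and at most one vertex of $H$ in its closure.

Contract each member of $Y$ to a node. We obtain a connected plane multigraph on $m$ nodes, whose edges are the chords and whose faces have at most three sides. Assign each item to a face whose closure contains it, and let the weight of a face be its fraction of the items. A face receives at most four items, so it weighs at most $1/50$.

It suffices to find a set $F$ of faces, of weight between $1/20$ and $19/20$, with $O(\sqrt m)$ boundary edges. These chords and their end posts form the fence. Around any other post or chord, either all faces are in $F$ or none is, and this defines the two regions.

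Take a breadth-first search tree, and call the depth of a node its *level*. The non-tree edges form a spanning tree of the dual, of maximum degree three. Hence some non-tree edge $uv$ has a fundamental cycle $C$ with weight more than $0.3$ on each side. Let $\ell$ be the smaller of the levels of $u$ and $v$.

For $1\le t<\ell$, remove from the dual all faces incident to a node of level less than $t$. Let $K(t)$ be the remaining component that contains the faces at $uv$. These sets decrease as $t$ increases, and they have two properties.

- The removed faces are connected in the dual, so both $K(t)$ and its complement are connected. The boundary of $K(t)$ is therefore a simple cycle. Each of its edges borders a removed face and a remaining face, so all its nodes have level $t$.
- If a node of $C$ has level greater than $t$, then all its faces lie in $K(t)$. This follows by walking down the tree to $u$ or $v$.

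Let $s=\lceil\sqrt m\rceil$ and $t_0=0$. For each $i\ge1$, choose a level $t_i\in((i-1)s,is]$ with at most $s$ nodes. Let $K_0$ be the set of all faces. For $i\geq1$, let $K_i=K(t_i)$ if $t_i<\ell$, and $K_i=\emptyset$ otherwise.

If some $K_i$ has weight between $1/20$ and $19/20$, we take it as $F$. Otherwise, for some $i$, the set $K_i\setminus K_{i+1}$ weighs more than $0.9$. Let $F$ be its part inside $C$, which weighs between $0.2$ and $0.7$. Each boundary edge of $F$ lies on the boundary of $K_i$, on the boundary of $K_{i+1}$, or on $C$ between levels $t_i$ and $t_{i+1}+1$. There are $O(s)$ such edges. ∎

We use Lemma 2 to split a region $W$. Call a set $X$ of objects *compatible* with $W$ if $X$ and the posts of $W$ together form a pairwise disjoint family, and no member of $X$ crosses a chord of the fence of $W$. To *cut $W$ using $X$* means to apply Lemma 2 to the posts of $W$, the members of $X$ and the sentinels.

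Let $A$ be either of the two resulting regions. Then $W\cap A$ is a region. The new fence, together with the old posts and chords lying in $A$, is a fence for it, because the other old posts and chords do not meet $A$.

A region is *simple* if its size is at most $k_0$, a sufficiently large absolute constant.

**Lemma 3.** *Let $W$ be a region of size at most $k$, and let $J$ be a set of at least $k^{35}$ pairwise disjoint objects in $W$. Then some simple region $R\subseteq W$ contains at least $|J|/k^{35}$ objects of $J$.*

*Proof.* Suppose $W$ has size $k>k_0$ and $|J|\ge k$. Let $X$ be a $k^{-2/3}$-net of $J$, so that $|X|\le k$. Cut $W$ using $X$, taking as items the chords of its fence and the marks of its posts other than sentinels.

The new fence has size $O(\sqrt k)$, and its chords cross no member of $X$. It therefore meets at most $O(\sqrt k)(k^{-2/3}|J|+1)\le |J|/2$ objects of $J$. One of the two pieces contains at least $|J|/4$ objects, and its size is at most $0.95k+O(\sqrt k)\le0.96k$.

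Repeat this at most $17\log k$ times. We lose a factor of at most $k^{34}$, so at least $k$ objects remain throughout. ∎

### 2.3 Containers

Let $\sigma,\sigma'$ be two walls. Their complement in the sphere is an annulus. An *arc* is a path in an object that joins $\sigma$ to $\sigma'$ and meets them only at its ends. Two disjoint arcs divide the annulus into two *sectors*.

A *container* is any of the following sets of objects:

- the set of all objects;
- a single object;
- the set of objects meeting a given wall;
- the set of objects having an arc whose interior lies in a given sector.

There are $N^{O(1)}$ containers, and they can be listed in polynomial time.

**Lemma 4.** *Let $\Lambda$ be a set of $q$ walls, and let $P$ be a set of pairwise disjoint objects, each meeting every wall of $\Lambda$. Then $P$ is covered by $O(q^3+1)$ containers, all of whose members meet every wall of $\Lambda$.*

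*Proof.* This is clear for $q\le1$. Otherwise, take in each object of $P$ a minimal connected subset that meets all walls of $\Lambda$. This subset is a tree. By minimality, each of its leaves lies on a wall that it meets nowhere else.

If such a tree has three leaves, it contains a tripod that meets three walls only at its ends. Three disjoint tripods on the same three walls would give a plane drawing of $K_{3,3}$. So at most $2\binom q3$ objects are of this kind, and we cover them by singletons.

Every other tree is an arc between two walls $\sigma,\sigma'\in\Lambda$, and it meets all the remaining walls. Fix $\sigma,\sigma'$ and suppose there are $k$ such arcs. They are cyclically ordered around the annulus. Their lifts to the universal cover form a doubly infinite sequence, and each lift separates the earlier ones from the later ones.

Let $\tau$ be another wall of $\Lambda$. A lift of $\tau$ is connected, so it meets a consecutive set of lifted arcs. This set includes a lift of each arc, so it includes $k$ consecutive lifts $\alpha_1,\dots,\alpha_k$. Break the cyclic order between the arcs below $\alpha_k$ and $\alpha_1$. Do this for every $\tau$, or make one arbitrary break if $q=2$. The arcs now fall into at most $q$ runs.

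Cover the objects of the first and last arc of each run by singletons. The other arcs of the run lie in the sector between these two. For every $\tau$, the run has a lift within the corresponding sequence $\alpha_1,\dots,\alpha_k$. Hence a piece of $\tau$ crosses the sector from the first arc to the last. Every arc from $\sigma$ to $\sigma'$ in the sector must meet this piece. So every object in the container of this sector meets all walls of $\Lambda$. ∎

## 3 Independent Set of Strings

We assume unit weights until the end of this section, and we assume that $n$ exceeds a suitable constant. Let
$$D=\lceil\log n\rceil,\qquad h=\lceil D^{1/5}\rceil,\qquad K=2^{2h^2}.$$
Logarithms are to base 2. Note that $2^h$ eventually exceeds every fixed power of $D$. We also assume for now that $\log N\le 2^h$.

### 3.1 A Separator

For a region $W$ and a set $\Lambda$ of walls, let $U(W,\Lambda)$ be the set of objects that lie in $W$ and meet every wall of $\Lambda$. We put the objects in a uniformly random order, and we need the following property of this order.

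**(P)** Suppose $U'\subseteq U$ are nonempty sets of the form $U(W,\Lambda)$, each with $W$ of size at most $D$ and $|\Lambda|\le4D$. If $|U'|\ge|U|/2^{h^2}$, then $U'$ contains one of the first $K$ objects of $U$.

A given pair violates (P) with probability at most $\exp(-2^{h^2})$. There are $N^{O(D)}=\exp(O(D2^h))$ pairs. So (P) holds with probability at least $1-n^{-2}$, and we assume that it does.

Let $\kappa$ be a constant such that Lemma 1(a) gives $(1/4)$-nets of size at most $\kappa$. A *sample* of a simple region $R$ is obtained by choosing at most $\kappa$ containers and taking from each the first $K$ of its objects that lie in $R$. If fewer than $K$ lie in $R$, we take them all.

A *division* of $R$ by a sample $S$ is a binary tree of regions, of depth at most $h$, with root $R$. At each internal node $W$ we have $|W|\ge200$, and we choose a compatible set $X\subseteq S$ with $|X|\le h^2$. The children of $W$ are obtained by cutting $W$ using $X$, with the marks in $W$ as items. The leaves at depth $h$ are called *cells*. Cells are pairwise disjoint, and each contains at most $(19/20)^h|R|$ marks.

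An *instance* is a triple $(R,\Lambda,J)$, where $R$ is a simple region, $J\subseteq U(R,\Lambda)$ is a nonempty set of pairwise disjoint objects, and
$$|\Lambda|\le 3\log\frac{n}{|U(R,\Lambda)|}.$$
The algorithm knows neither $\Lambda$ nor $J$.

**Lemma 5.** *There is a constant $c_0$ such that every instance $(R,\Lambda,J)$ with $|J|\ge2^{c_0h}$ satisfies one of the following.*

*(a) There is an instance $(R',\Lambda',J')$ with $R'\subseteq R$, $|J'|\ge|J|/2^{O(h)}$ and $|U(R',\Lambda')|\le|U(R,\Lambda)|/2^{h^2}$.*

*(b) There are a sample $S$ of $R$, a division of $R$ by $S$, and simple regions $R_1,\dots,R_s$ inside distinct cells, which together contain at least $|J|/D^{O(1)}$ objects of $J$.*

The proof has four steps. First we divide $J$ in two ways, into small disjoint regions and into classes that behave alike toward walls. Second, we look for proxies in each region, and a failure gives outcome (a). Third, we choose constantly many proxies for each class and place them in a sample. Fourth, we cut along the proxies. We choose $c_0$ after all other constants, and we write $U=U(R,\Lambda)$.

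**Step 1:** We cut $R$ recursively to depth $420h$. At a region $W$ containing a set $J_W\subseteq J$, we cut using an $h^{-4}$-net of $J_W$, with the marks of $J_W$ as items. If $|J_W|<200$, we leave $W$ uncut.

Each net has $O(h^4\log h)$ members. By induction, each cut has size at most $h^{5/2}$ and each region has size $O(h^{7/2})\le D$. A cut meets at most $h^{5/2}(h^{-4}|J_W|+1)$ objects of $J_W$. Hence the cuts together meet at most $|J|/2$ objects.

Call the final regions *parts*, and let $J_1$ be the set of objects of $J$ lying in parts. There are $2^{O(h)}$ parts. Since $(19/20)^{14}<1/2$, each contains at most $2^{-30h}|J|$ objects of $J_1$.

Next we partition $J_1$ into *atoms*, in the manner of regularity lemmas for bounded VC-dimension [13]. Let $v$ be a uniformly random member of $J_1$, and start with a single atom. Suppose that for some wall, the event that $v$ meets it has conditional entropy more than $2^{-2h}$, given the atom of $v$. Then split all atoms by this wall, and repeat.

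After $k$ splits, the entropy of the atom of $v$ exceeds $k2^{-2h}$. By Lemma 1(b) it is at most $4\log k+O(1)$. So we stop with $k\le2^{3h}$, and there are at most $2^{13h}$ atoms.

Call a wall *full* for an atom if it misses at most a $1/(32D)$ fraction of that atom. If a wall meets a fraction $p$ of an atom for which it is not full, then the binary entropy of $p$ is at least $p(1-p)\ge p/(32D)$. Summing over the atoms gives the following.

**(H)** Every wall meets at most $32D\,2^{-2h}|J|$ objects in atoms for which it is not full.

A *group* is the set of objects of one atom that lie in one part. Fix a constant $c_1$ such that there are at most $2^{(c_1-1)h}$ groups. A group is *large* if it has at least $2^{-c_1h}|J|$ objects. The other groups contain at most $2^{-h}|J|$ objects in total.

**Step 2:** Let $G$ be a large group, lying in the part $Q$. Among the first $K$ objects of $U$, let $A$ consist of those that lie in $Q$. Repeat the following while $A$ is nonempty. If some wall misses at most a $1/(2D)$ fraction of $G$ but meets at most half of $A$, record this wall and delete from $A$ the objects that miss it. If there is no such wall, stop.

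At most $2h^2+1\le D$ walls are recorded. So at least half of $G$ meets all of them. Let $\Lambda'$ consist of $\Lambda$ and the recorded walls.

Suppose $A$ ends up empty. Then $U(Q,\Lambda')$ contains none of the first $K$ objects of $U$. Since $|\Lambda'|\le4D$, property (P) gives
$$|U(Q,\Lambda')|<|U|/2^{h^2}.$$
Apply Lemma 3 to $Q$ and the members of $G$ that meet all recorded walls. We get a simple region $R'\subseteq Q$ containing a set $J'$ of at least $|G|/(2D^{35})$ of them. We added at most $3h^2$ walls, so $(R',\Lambda',J')$ is an instance. This is outcome (a).

From now on, assume that every large group $G$ ends with a nonempty set $A(G)$. Any wall that misses at most a $1/(2D)$ fraction of $G$ then meets more than half of $A(G)$.

**Step 3:** Call an atom *good* if it has at least $2^{-14h}|J|$ objects and at least half of them are in large groups. The other atoms contain at most $3\cdot2^{-h}|J|$ objects in total.

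We process the good atoms one at a time and give each at most $\kappa$ *proxies*. Each proxy lies in a part, which we then call *used*. The used parts contain at most $\kappa2^{-17h}|J|$ objects of $J_1$ at any time.

Let $\mathcal A$ be the current atom. Consider its large groups in unused parts, and let $T$ be their total size. Then $T\ge|\mathcal A|/4$. For each such group $G$, independently pick a uniformly random member of $A(G)$ and give it weight $|G|$. The picked objects lie in distinct parts, so they are pairwise disjoint.

Let $\sigma$ be a wall that is full for $\mathcal A$. The groups of which $\sigma$ misses more than a $1/(2D)$ fraction have total size at most $|\mathcal A|/16\le T/4$. By Step 2, the expected weight of the picked objects meeting $\sigma$ is at least $3T/8$.

Each weight is at most $2^{-30h}|J|$, while $T\ge2^{-14h}|J|/4$. By Hoeffding's inequality, the weight meeting $\sigma$ falls below $T/4$ with probability at most $\exp(-2^{15h})$. There are only $\exp(O(2^h))$ walls. So we can fix the picks such that every full wall meets weight at least $T/4$. The proxies of $\mathcal A$ are a $(1/4)$-net of these picks. Thus:

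**(N)** Every wall that is full for a good atom meets one of its proxies.

All the proxies lie in distinct parts, so they are pairwise disjoint. They also belong to $U$. By Lemma 4, they are covered by $O(D^3)$ containers whose members all meet every wall of $\Lambda$. The proxies of any one atom lie in at most $\kappa$ of these containers.

By averaging, there is one choice of at most $\kappa$ containers that holds all proxies of atoms making up a $1/D^{O(1)}$ fraction of $J$. Let $J_2$ consist of the objects of these atoms that lie in unused parts. Then $|J_2|\ge|J|/D^{O(1)}$, and no object of $J_2$ meets any proxy.

Let $S$ be the sample of $R$ given by these containers. Each container, restricted to $R$, is a subset of $U$. Each proxy is among the first $K$ objects of $U$, and hence among the first $K$ objects of any subset of $U$ that contains it. So $S$ includes the proxies of every atom represented in $J_2$.

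**Step 4:** We now construct a division of $R$ by $S$. At each node $W$ we keep a set $J_W\subseteq J_2$ of objects lying in $W$. We maintain that no proxy of an atom represented in $J_W$ crosses a chord of the fence of $W$. At the root we take $J_R=J_2$. The condition holds there because all proxies lie in $R$.

If $|J_W|<200$, we make $W$ a leaf and discard $J_W$. Otherwise, give each proxy a weight equal to the number of objects of its atom in $J_W$. The total weight is at most $\kappa|J_W|$. By Lemma 1(a), the proxies of positive weight have an $\varepsilon$-net $X$ with
$$|X|\le h^2,\qquad \varepsilon=O(h^{-2}\log h).$$
The posts of $W$ are posts of $R$, sentinels or proxies, so $X$ is compatible with $W$. We cut $W$ using $X$.

If $W$ has $y$ posts, the cut has size $O(\sqrt{y+h^2})$. So $\sqrt{y+h^2}$ grows by $O(1)$ per level. It follows that every cut has size $O(h)$ and every region in the division has size $O(h^2)$.

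For each chord $\sigma$ of the cut, we discard two kinds of objects from $J_W$.

- We discard the objects whose atom has a proxy crossing $\sigma$. Since $\sigma$ crosses no member of $X$, there are at most $\varepsilon\kappa|J_W|$ of these.
- We discard any other objects that meet $\sigma$. By (N), the chord $\sigma$ is not full for their atoms. By (H), there are at most $32D\,2^{-2h}|J|$ of them.

Each remaining object avoids the whole cut, and we pass it to the child that contains it. This preserves the condition on proxies.

Let $s_i$ be the sum of $|J_W|$ over the nodes at depth $i$. There are at most $2^i$ such nodes, so
$$s_{i+1}\ \ge\ \Big(1-O\Big(\frac{\log h}{h}\Big)\Big)s_i-2^i\Big(O(hD\,2^{-2h})|J|+200\Big).$$
Consequently,
$$s_h\ \ge\ \frac{|J_2|}{h^{O(1)}}-O(hD\,2^{-h})|J|-200\cdot2^h\ \ge\ \frac{|J|}{D^{O(1)}}.$$

The cells with $|J_W|<D^{35}$ contribute at most $2^hD^{35}\le s_h/2$ to this sum. In every other cell, Lemma 3 gives a simple region containing at least $|J_W|/D^{35}$ objects of $J_W$. This is outcome (b), and the lemma is proved. ∎

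### 3.2 Algorithmic Aspects

We first describe an algorithm that guesses its separators, and bound its approximation ratio. We then show that all guesses can be tried in polynomial time.

**Nondeterministic Algorithm.** We process the simple regions $R$ in order of increasing $|R|$. For each one we compute a set $F(R)$ of pairwise disjoint objects lying in $R$.

1. Let $F(R)$ consist of one object in $R$, or be empty if there is none.
2. Guess a sample $S$ of $R$ and a division of $R$ by $S$.
3. For each cell $W$, take the largest set $F(R')$ over all simple regions $R'\subseteq W$. These sets are already computed, because $|R'|\le|W|<|R|$.
4. If the union of the sets from step 3 is larger than $F(R)$, replace $F(R)$ by it.

The union in step 4 is independent because the cells are disjoint. We output the largest set computed. Note that the algorithm takes no action corresponding to outcome (a) of Lemma 5.

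**Approximation Ratio.** Assume that each guess makes $F(R)$ as large as possible. Let $f(R)$ be the largest size of $F(R')$ over simple regions $R'\subseteq R$. The *potential* of an instance $(R,\Lambda,J)$ is
$$\psi=\log|R|+\log|U(R,\Lambda)|,$$
which lies between $0$ and $2D$.

**Lemma 6.** *Let $\lambda=c(\log D)/h$ for a sufficiently large constant $c$. Every instance $(R,\Lambda,J)$ of potential $\psi$ satisfies $f(R)\ge|J|\,2^{-\lambda\psi-c_0h}$.*

*Proof.* We use induction on $\lfloor\psi\rfloor$. If $|J|<2^{c_0h}$, the single object from step 1 suffices. Otherwise we apply Lemma 5.

In outcome (a), the potential of $(R',\Lambda',J')$ is at most $\psi-h^2$. Hence
$$f(R)\ \ge\ f(R')\ \ge\ |J|\,2^{-O(h)}\,2^{\lambda h^2}\,2^{-\lambda\psi-c_0h}.$$
This suffices, since $\lambda h^2=ch\log D$.

In outcome (b), let $J_i$ be the set of objects of $J$ in $R_i$, and ignore the empty sets. Each $(R_i,\Lambda,J_i)$ is an instance, because $U(R_i,\Lambda)\subseteq U(R,\Lambda)$. Its potential is at most $\psi-h/20$, because $|R_i|\le(19/20)^h|R|$. The algorithm can guess this sample and this division, so
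$$f(R)\ \ge\ \sum_i f(R_i)\ \ge\ |J|\,D^{-O(1)}\,2^{\lambda h/20}\,2^{-\lambda\psi-c_0h}.$$
This suffices, since $2^{\lambda h/20}=D^{c/20}$. ∎

Take $R$ to be the whole plane, $\Lambda=\emptyset$, and $J$ an optimal solution. Lemma 6 gives the ratio
$$2^{2\lambda D+c_0h}=2^{O(D^{4/5}\log D)}.$$

**Removing the Guesses.** There are $N^{O(1)}$ simple regions, and each has $N^{O(1)}$ samples. We try them all. For a fixed sample $S$, we find the best division recursively. At a node $W$ we try every compatible $X\subseteq S$ with $|X|\le h^2$, compute the cut by Lemma 2, and solve the two children separately. We also allow $W$ to be a leaf.

Since $|S|\le\kappa2^{2h^2}$, there are $2^{O(h^4)}$ choices of $X$ at each node. The depth is $h$, so the recursion makes $2^{O(h^5)}=n^{O(1)}$ calls. Each call takes time polynomial in $N$.

It remains to remove two assumptions. Suppose first that $\log N>2^h$. The scheme of Bonnet and Chang [4] applies to string graphs by the separator theorem of Matoušek [14]. It finds a solution of at least half the optimal weight in time $\exp((\log n)^{O(1)})$, plus a polynomial in the encoding length of the weights. Since $(\log n)^{O(1)}=O(2^h)$, this is polynomial in the input size, and we use it instead.

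For general weights, let $w$ be the largest weight. Discard the objects lighter than $w/(2n)$, which loses at most half of the optimum. Divide the rest into $O(\log n)$ classes, each with weights within a factor of two. Run the unweighted algorithm on each class, with the same parameters, and return the heaviest result. This costs a further factor $O(\log n)$. We have proved our main result.

**Theorem 1.** *There is a randomized algorithm that, given $n$ weighted connected subgraphs of a planar graph, runs in time polynomial in the input size and returns a set of pairwise disjoint subgraphs. With probability at least $1-1/n$, its weight is within a factor $2^{O(\log^{4/5}n\,\log\log n)}$ of the optimum. The same holds for $n$ weighted polygons or polygonal curves with arbitrarily many vertices and crossings.*

## 4 Discussion

Theorem 1 breaks the $n^{\varepsilon}$ barrier for string graphs, but it does not decide whether they admit a constant ratio or a polynomial-time approximation scheme. Also, our bound depends on $n$, so the guarantee of [7] is better when the optimum is very small.

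One source of waste is that we guess a whole net at each level, although only a square root of its members appear on the separator. Naming just those members would improve the exponent $4/5$. For this, the chords of the separator would need short descriptions of their own.

Our algorithm also needs a drawing of the strings, whereas the QPTAS of [4] needs only the intersection graph. Can a subpolynomial ratio be obtained in polynomial time from the graph alone? This seems to require a graph-theoretic substitute for Lemma 4, and such a substitute might also apply to graphs that exclude a fixed induced minor.
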